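\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fock}{\mathfrak{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dom}{\mathscr{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
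\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Irreducibility of the Energy Representation]{Irreducibility of the Energy Representation in Dimension Two and Decomposition of Dirichlet Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy representation of the group of smooth compactly supported maps from a manifold to a compact semisimple Lie group. We prove that it is irreducible on every surface, for every value of the coupling constant. This was known only under a lower bound on the lengths of the roots. The proof applies in all dimensions $d\geq 2$ and allows for measurable, degenerate metrics. It also applies to strongly local Dirichlet spaces with carr\'e du champ whose ergodic decomposition has no atoms.
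\end{abstract}

\subjclass[2020]{22E66; secondary 22E67, 31C25, 60H40}
\keywords{energy representation, gauge group, ergodic decomposition, Dirichlet forms}
\maketitle

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $d$ with a smooth positive weight $\rho$. Let $G$ be a compact connected semisimple Lie group, and fix an invariant scalar product on its Lie algebra $\fg$. The Dirichlet form $\int|\dd p|^2\rho\,\dd\mathrm{vol}_g$ gives rise to a unitary representation of the gauge group $C_c^\infty(M,G)$, the \emph{energy representation}
\begin{equation}\label{eq:Classical}
\big(U(\psi)F\big)(\omega)=e^{i\la\omega,\,\dd\psi\,\psi^{-1}\ra}\,F\big(\Ad_\psi^{-1}\omega\big),\qquad F\in L^2(\mu),
\end{equation}
where $\mu$ is the white noise on $\fg$-valued $1$-forms. It was introduced by Ismagilov~\cite{Ism76}, by Gelfand, Graev and Vershik~\cite{GGV77}, and by Albeverio and H{\o}egh-Krohn~\cite{AH78}. The first question about $U$ is whether it is irreducible. It is known that
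\begin{itemize}
\item if $d=1$, then $U$ is reducible~\cite{AHT81}, see also~\cite{ADGV16};
\item if $d\geq3$, then $U$ is irreducible, as shown by Albeverio, H{\o}egh-Krohn and Testard~\cite{AHT81} after earlier results for $d\geq5$ in~\cite{Ism76} and for $d\geq4$ in~\cite{GGV81};
\item if $d=2$, then $U$ is irreducible \emph{provided that the roots of $\fg$ are long enough}~\cite{AHT81}, with a better threshold due to Wallach~\cite{Wal87}.
\end{itemize}

For a given scalar product on $\fg$, the last condition is an upper bound on $\rho$. It cannot be arranged by passing to small scales, since the energy of a surface is conformally invariant: $\rho$ is a true coupling constant. The condition comes from the method. One restricts $U$ to maps with values in a maximal torus, and shows that a Gaussian measure is singular to its translates by randomly placed point charges. On a surface this is obtained only for large charges. To our knowledge, the remaining case has been open since~\cite{AHT81}, cf.~\cite{AHMTT93,And10}.

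Our approach has a parallel in the ergodic decomposition of Dirichlet forms. Dello Schiavo~\cite{DS23} cuts a Dirichlet form along its invariant sets $B$. Multiplication by $\one_B$ commutes with the semigroup and with the carr\'e du champ, and this commutation yields a direct integral
\[
E=\int_Z^\oplus E_\zeta\,\dd\nu(\zeta).
\]
When $\nu$ has no atoms, we perform the same cut on functions of \emph{two} variables.

To see why this helps, take an antisymmetric kernel $K=p\otimes q-q\otimes p$. It defines a quadratic expression in the generators of $U$. After normal ordering, this expression is the sum of
\begin{itemize}
\item a single field operator, which depends on $K$ only through the $1$-form $p\,\dd q-q\,\dd p$;
\item a remainder, controlled by Hilbert--Schmidt norms of $K$ and of its derivatives.
\end{itemize}
Now partition the space into small invariant sets $B$, and retain only the part of $K$ on the squares $B\times B$. Since $\dd$ commutes with $\one_B$, the $1$-form is unchanged, while the Hilbert--Schmidt norms become small. Thus, if $\nu$ has no atoms, then the generators of $U$ recover the field operators, and with them a maximal abelian algebra.

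A connected manifold has no non-trivial invariant sets. It can still be cut approximately, by a partition of unity of mesh $r$, and the largest squared Hilbert--Schmidt norm is then of order $r^{d-2}$. For $d=2$ this does not tend to zero. However, it is bounded, and the kernels concentrate on the diagonal. The remainder therefore tends to zero \emph{weakly}, whatever the coupling constant, and this turns out to suffice.

We have three aims:
\begin{itemize}
\item to give a criterion for irreducibility that involves only the underlying Dirichlet form;
\item to verify it for forms with diffuse ergodic decomposition, and for all manifolds with $d\geq2$;
\item to deduce the structure of the local algebras, and to classify the representations.
\end{itemize}

For manifolds we obtain the following. The representation~\eqref{eq:Classical} corresponds to $\gamma=\rho\,g^{-1}$ and $m=\mathrm{vol}_g$.

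\begin{theorem*}
Let $M$ be a manifold of dimension $d\geq2$ with a smooth positive measure $m$, and let $\gamma$ be a locally bounded Borel field of non-negative symmetric bilinear forms on $T^*M$. Let $G$ be a compact connected semisimple Lie group with any invariant scalar product on $\fg$. Denote by $U_\gamma$ the energy representation of $C_c^\infty(M,G)$ defined by the form $\int\gamma(\dd p,\dd p)\,\dd m$. Then,
\begin{enumerate}[$(i)$]
\item $U_\gamma$ is irreducible;
\item for every open $O\subset M$, the maps supported in $O$ generate the type~$\mathrm I$ factor of all bounded operators on the Fock space over $O$;
\item $U_\gamma$ and $U_{\gamma'}$ are equivalent if and only if $\gamma=\gamma'$ $m$-a.e.
\end{enumerate}
\end{theorem*}

\subsection*{Plan of the work}
In \S\ref{s:Dir} we define energy representations over a direct integral of cotangent spaces, and compute the quadratic expressions mentioned above. The criterion is proved in \S\ref{ss:Criterion}. It is applied to exact decompositions in \S\ref{ss:Diffuse} and to approximate ones in \S\ref{ss:Manifold}, where $(i)$ and $(ii)$ are proved. We give examples in \S\ref{ss:Examples}. Assertion $(iii)$, non-trivial bundles and non-semisimple groups are treated in \S\ref{ss:Appl}.

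\subsection*{Bibliographical note}
The scheme of first finding multiplication operators in the algebra generated by $U$, and then invoking ergodicity, is that of the works quoted above. What is new is the way in which these operators are produced. Shimada~\cite{Shi05} also worked with the generators of $U$ and with Fock expansions, and stated irreducibility for compact manifolds of every dimension. That statement includes the reducible case $d=1$, and the proof is reported to be flawed in~\cite{And10}. We use no earlier irreducibility result for $U$. For Fock spaces we refer to~\cite{Jan97,Par92}; one elementary bound is proved in the Appendix.

\section{Direct Integrals and Energy Representations}\label{s:Dir}

Hilbert spaces are separable, and manifolds are second countable and not necessarily connected. In this section $G$ is any compact connected Lie group, realized as a group of real orthogonal matrices, and $\fg$ carries an $\Ad$-invariant scalar product.

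\subsection{Differentials}
Only the following structure is needed.

\begin{assumption}\label{ass:Main}
We are given
\begin{enumerate}[$(a)$]
\item a standard $\sigma$-finite measure space $(X,m)$, and a direct integral $\cT=\int_X^\oplus T_x\,\dd m(x)$ of real Hilbert spaces;
\item a real subalgebra $\cA\subset L^\infty(m)$ and a linear map $\dd\colon\cA\to\cT$, such that $\sigma(p)\in\cA$ and $\dd\sigma(p)=\sigma'(p)\,\dd p$ for all $p\in\cA$ and all $\sigma\in C^\infty(\R)$ with $\sigma(0)=0$.
\end{enumerate}
\end{assumption}

Polarizing the case $\sigma(t)=t^2$ gives the Leibniz rule. We write $|u|$ for the pointwise norm of $u\in\cT$. The Hilbert tensor product $\cT\otimes\cT$ is identified with the direct integral of the spaces $T_x\otimes T_y$ over $m\otimes m$.

\begin{example}[Manifolds]\label{ex:Manifold}
Let $(M,m,\gamma)$ be as in the Introduction. Take $\cA=C_c^\infty(M)$, $T_x=T_x^*M/\ker\gamma_x$, and the usual differential. Smooth compactly supported $1$-forms are dense in $\cT$.
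\end{example}

\begin{example}[Dirichlet spaces]\label{ex:Dirichlet}
Let $(E,\dom(E))$ be a quasi-regular strongly local Dirichlet form on $L^2(m)$ with carr\'e du champ $\Gamma$, and set $\cA=\dom(E)\cap L^\infty(m)$. There exist $\cT$ and $\dd$ as in Assumption~\ref{ass:Main} such that $\la\dd p,\dd q\ra_{T_x}=\Gamma(p,q)(x)$ a.e., and such that countably many differentials are total in almost every fibre. See~\cite[Ch.~3, App.~D]{Ebe99}, and~\cite[\S I.6]{BH91} for the chain rule.

The vectors $p^2\dd q$, with $p,q\in\cA$, are total in $\cT$. Indeed, suppose that $u$ is orthogonal to all of them. The indicator of any set of finite measure is a bounded a.e.\ limit of elements of $\cA$. Hence $\la u,\dd q\ra_{T_x}=0$ a.e.\ for every $q$, and so $u=0$.
\end{example}

\subsection{Fock spaces}
For a real Hilbert space $H$, let $\Fock(H)$ be the symmetric Fock space over its complexification, with vacuum $\Omega$. For $h\in H$ let $a^*(h)$ and $a(h)$ be the creation and annihilation operators, so that $[a(h),a^*(k)]=\la h,k\ra$. They act on the linear span $\cP$ of the \emph{monomials}
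\begin{equation}\label{eq:Monomial}
F=a^*(h_1)\cdots a^*(h_N)\Omega,\qquad N\geq0,\quad h_j\in H .
\end{equation}
We write $F_j$, resp.\ $F_{jl}$, for the monomial $F$ with its $j$-th factor, resp.\ its $j$-th and $l$-th factors, removed. Set
\[
A(h)=a^*(h)+a(h),\qquad \Pi(h)=a^*(h)-a(h),\qquad W(h)=e^{\Pi(h)} .
\]
An orthogonal operator $V$ on $H$ has a second quantization $\Fock(V)$, and
\[
W(h)W(k)=W(h+k),\qquad \Fock(V)W(h)=W(Vh)\Fock(V).
\]
If $L$ is bounded and skew-adjoint on $H$, then the generator $\Lambda(L)$ of $\Fock(e^{tL})$ satisfies
\begin{equation}\label{eq:Lambda}
\Lambda(L)F=\sum_j a^*(Lh_j)F_j,\qquad [\Lambda(L),a^*(h)]=a^*(Lh),\qquad [\Lambda(L),a(h)]=a(Lh).
\end{equation}

We shall use three standard facts.
\begin{enumerate}[$(\mathrm{F}1)$]
\item The Wiener--It\^o--Segal isomorphism identifies $\Fock(H)$ with $L^2(\mu)$ for a Gaussian measure $\mu$, and $\Omega$ with the constant $1$. The operators $e^{iA(h)}$ generate the maximal abelian algebra $L^\infty(\mu)$ of multiplication operators. Their exponential series converge on $\cP$.
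\item The operators $W(h)$ and $e^{iA(h)}$ are strongly continuous in $h$, and together they generate the algebra $\cB(\Fock(H))$ of all bounded operators.
\item One has $\Fock(H_1\oplus H_2)=\Fock(H_1)\otimes\Fock(H_2)$, and the operators $W(h)$, $e^{iA(h)}$ and $\Fock(V_1\oplus V_2)$ factor accordingly.
\end{enumerate}

\subsection{Energy representations}
From now on $H=\cT\otimes\fg$. Let $\cG$ be the group of $G$-valued maps on $X$ generated by the maps $\exp(p\xi)$, with $p\in\cA$ and $\xi\in\fg$. For $\psi\in\cG$ the matrix entries of $\psi-1$ belong to $\cA$, and we set $\beta(\psi)=\dd(\psi-1)\,\psi^{-1}$. By the Leibniz and chain rules,
\[
\beta(\psi\psi')=\beta(\psi)+\Ad_\psi\beta(\psi'),\qquad \beta(\exp(p\xi))=\dd p\otimes\xi .
\]
In particular $\beta$ takes values in $H$, where $\Ad_\psi$ acts fibrewise as an orthogonal operator.

\begin{definition}[Energy representation]
The \emph{energy representation} of $\cG$ on $\Fock(H)$ is
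\begin{equation}\label{eq:U}
U(\psi)=W(\beta(\psi))\,\Fock(\Ad_\psi).
\end{equation}
\end{definition}

In Example~\ref{ex:Manifold}, the same formula defines the representation $U_\gamma$ of the group $C_c^\infty(M,G)\supset\cG$. The second quantization of multiplication by $i$ commutes with $\Fock(\Ad_\psi)$ and conjugates $W(h)$ to $e^{iA(h)}$. Hence~\eqref{eq:U} and~\eqref{eq:Classical} are unitarily equivalent.

For $\phi=p\xi$ write $\dd\phi=\dd p\otimes\xi$, and let $\ad_\phi$ be the bounded skew-adjoint operator $u\otimes\eta\mapsto pu\otimes[\xi,\eta]$. Then $U(\exp t\phi)=W(t\,\dd\phi)\Fock(e^{t\ad_\phi})$. On $\cP$ this group is strongly differentiable at $t=0$, with derivative
\[
J(\phi)=\Pi(\dd\phi)+\Lambda(\ad_\phi)\colon\cP\longrightarrow\cP .
\]

\subsection{Kernels}
By a \emph{kernel} we mean an element $K=\sum_ip_i\otimes q_i$ of the algebraic tensor product $\cA\otimes\cA$ which is antisymmetric, i.e.\ $\sum_iq_i\otimes p_i=-K$. Its \emph{trace} is the vector $\tr K=\sum_ip_i\,\dd q_i\in\cT$. By antisymmetry,
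\begin{equation}\label{eq:Antisym}
\sum_ip_iq_i=0,\qquad \sum_i\la\dd p_i,\dd q_i\ra=0,\qquad \sum_iq_i\,\dd p_i=-\tr K .
\end{equation}

\begin{definition}[Null sequences, attainable vectors]
A sequence of kernels $K_n=\sum_ip_i\otimes q_i$, where $p_i$ and $q_i$ depend on $n$, is \emph{null} if for all $u,u'\in\cT$ the three tensors
\begin{equation}\label{eq:Tensors}
\sum_i\dd p_i\otimes\dd q_i,\qquad \sum_ip_iu\otimes\dd q_i,\qquad \sum_ip_iu\otimes q_iu'
\end{equation}
tend to zero weakly in $\cT\otimes\cT$. A vector $v\in\cT$ is \emph{attainable} if there is a null sequence with $\tr K_n=v$ for every $n$.
\end{definition}

Along a null sequence $\sum_i\dd p_i\otimes q_iu$ also tends to zero weakly, since up to sign it is the transpose of the second tensor in~\eqref{eq:Tensors}. The next computation is the core of the paper.

\begin{proposition}\label{p:Key}
Let $K_n=\sum_ip_i\otimes q_i$ be a null sequence with $\tr K_n=v$. For $\xi,\eta\in\fg$ set $\phi_i=p_i\xi$, $\phi_i'=q_i\eta$ and $w=v\otimes[\xi,\eta]$. Then, for every $F\in\cP$, weakly in $\Fock(H)$ as $n\to\infty$,
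\begin{enumerate}[$(i)$]
\item both $\sum_iJ(\phi_i)J(\phi_i')F$ and $\sum_iJ(\phi_i')J(\phi_i)F$ converge to $A(w)F$;
\item $\sum_i\big(J(\phi_i)+A(\dd\phi_i)\big)a^*(\dd\phi_i')F$ converges to $a^*(w)F$.
\end{enumerate}
\end{proposition}

\begin{proof}
By linearity we may take $F$ as in~\eqref{eq:Monomial}, with $h_j=u_j\otimes\xi_j$. Abbreviate
\[
k_i=\dd\phi_i,\qquad k_i'=\dd\phi_i',\qquad L_i=\ad_{\phi_i},\qquad L_i'=\ad_{\phi_i'} .
\]
It follows from~\eqref{eq:Antisym} that
\begin{equation}\label{eq:Contractions}
\sum_iL_iL_i'=0,\qquad \sum_i\la k_i,k_i'\ra=0,\qquad \sum_iL_ik_i'=w,\qquad \sum_iL_i'k_i=(-v)\otimes[\eta,\xi]=w .
\end{equation}

\smallskip\noindent\emph{1. Negligible terms.}
Let $\alpha_i$ stand either for $k_i$ or for $L_ih_j$, and let $\alpha_i'$ stand either for $k_i'$ or for $L_i'h_l$, where $j$ and $l$ are fixed. In each of the four cases, $\sum_i\alpha_i\otimes\alpha_i'$ is the tensor product of a weakly null sequence in $\cT\otimes\cT$ with a fixed element of $\fg\otimes\fg$. It is therefore weakly null in $H\otimes H$. By Lemma~\ref{l:Wick}, for each fixed $F'\in\cP$ the vectors
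\begin{gather*}
\sum_ia^*(\alpha_i)a^*(\alpha_i')F',\qquad \sum_ia^*(\alpha_i)a(\alpha_i')F',\\
\sum_ia^*(\alpha_i')a(\alpha_i)F',\qquad \sum_ia(\alpha_i)a(\alpha_i')F'
\end{gather*}
tend to zero weakly. We call \emph{negligible} any fixed finite linear combination of such vectors.

\smallskip\noindent\emph{2. Normal ordering.}
We omit the index $i$. The four summands of $J(\phi)J(\phi')F$ are
\begin{align*}
\Pi(k)\Pi(k')F&=-\la k,k'\ra F+\big(a^*(k)a^*(k')-a^*(k)a(k')-a^*(k')a(k)+a(k)a(k')\big)F,\\
\Lambda(L)\Pi(k')F&=a^*(Lk')F+\sum_ja^*(Lh_j)\Pi(k')F_j,\\
\Pi(k)\Lambda(L')F&=a(L'k)F+\sum_ja^*(L'h_j)\Pi(k)F_j,\\
\Lambda(L)\Lambda(L')F&=\sum_ja^*(LL'h_j)F_j+\sum_{j\neq l}a^*(Lh_j)a^*(L'h_l)F_{jl}.
\end{align*}
The first line is the canonical commutation relation. The second and the fourth follow from~\eqref{eq:Lambda} and $a(k')F=\sum_l\la k',h_l\ra F_l$. The third follows from the second, since $[\Lambda(L'),\Pi(k)]=\Pi(L'k)$.

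Now sum over $i$. In each line, the second term on the right becomes negligible. By~\eqref{eq:Contractions}, the first terms become $0$, $a^*(w)F$, $a(w)F$ and $0$, respectively. This proves the first convergence in~$(i)$. To obtain the second, apply the first to the null sequence $-K_n=\sum_iq_i\otimes p_i$ and to the pair $(\eta,\xi)$, which give the same vector $w$.

\smallskip\noindent\emph{3. Proof of $(ii)$.}
Since $J(\phi)+A(k)=\Lambda(L)+2a^*(k)$, we have
\[
\big(J(\phi)+A(k)\big)a^*(k')F=a^*(Lk')F+\sum_ja^*(Lh_j)a^*(k')F_j+2a^*(k)a^*(k')F .
\]
After summation over $i$, the first term equals $a^*(w)F$ and the others are negligible.
\end{proof}

\section{Irreducibility}

Unless otherwise stated, $G$ is now semisimple, so that $\fg$ is spanned by commutators.

\subsection{The algebra of multiplication operators}\label{ss:Criterion}
As in the construction of direct integrals in~\cite[\S3.2]{DS23}, the main step is to show that a given operator commutes with an algebra of diagonal operators.

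\begin{theorem}[Irreducibility criterion]\label{t:Criterion}
Let Assumption~\ref{ass:Main} hold. If the attainable vectors are total in $\cT$, then the energy representation of $\cG$ is irreducible.
\end{theorem}

\begin{proof}
Let $T$ be a bounded operator commuting with $U(\cG)$. We show that $T$ is a scalar. Note that the vectors $w=v\otimes[\xi,\eta]$, with $v$ attainable and $\xi,\eta\in\fg$, are total in $H$.

\smallskip\noindent\emph{1. Generators.}
Differentiating $\la U(\exp t\phi)F,TF'\ra=\la F,TU(\exp(-t\phi))F'\ra$ at $t=0$ gives
\begin{equation}\label{eq:WeakJ}
\la J(\phi)F,TF'\ra=-\la F,TJ(\phi)F'\ra,\qquad F,F'\in\cP .
\end{equation}
The generators leave $\cP$ invariant, so we may apply this identity twice. With the notation of Proposition~\ref{p:Key},
\[
\Big\la\sum_iJ(\phi_i)J(\phi_i')F,\;TF'\Big\ra=\Big\la T^*F,\;\sum_iJ(\phi_i')J(\phi_i)F'\Big\ra .
\]
The vectors $TF'$ and $T^*F$ do not depend on $n$. Hence Proposition~\ref{p:Key}$(i)$ yields
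\begin{equation}\label{eq:WeakA}
\la A(w)F,TF'\ra=\la F,TA(w)F'\ra,\qquad F,F'\in\cP .
\end{equation}
Both sides are linear and continuous in $w$, thus~\eqref{eq:WeakA} holds for every $w\in H$.

\smallskip\noindent\emph{2. Decomposability.}
Iterating~\eqref{eq:WeakA} and summing the exponential series, we find that $T$ commutes with $e^{iA(w)}$ for every $w\in H$. By $(\mathrm F1)$, $T$ is the multiplication by a function $f\in L^\infty(\mu)$, and $f=T\Omega$.

\smallskip\noindent\emph{3. Ergodicity.}
Since $J(\phi)\Omega=A(\dd\phi)\Omega$, the identities~\eqref{eq:WeakJ} and~\eqref{eq:WeakA} with $F'=\Omega$ give
\[
\big\la\big(J(\phi)+A(\dd\phi)\big)F,f\big\ra=0,\qquad F\in\cP,
\]
for every $\phi=p\xi$. By Proposition~\ref{p:Key}$(ii)$, $f$ is orthogonal to $a^*(w)\cP$ for a total set of vectors $w$, hence for all $w\in H$. So $f$ is orthogonal to every monomial of positive degree, and is therefore constant.
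\end{proof}

\subsection{Irreducibility: diffuse case}\label{ss:Diffuse}
Let $(E,\dom(E))$ be as in Example~\ref{ex:Dirichlet}. A measurable set $B$ is \emph{invariant} if $\one_B\dom(E)\subset\dom(E)$ and $E(\one_Bp,q)=E(p,\one_Bq)$ for all $p,q\in\dom(E)$. Invariant sets form a $\sigma$-algebra~\cite[\S3.1]{DS23}.

We need the following observation from~\cite[Appendix]{DS23}. In the identity
\[
2\int h\,\Gamma(p,q)\,\dd m=E(p,qh)+E(ph,q)-E(pq,h),\qquad p,q,h\in\cA,
\]
replacing $p$ by $\one_Bp$ has the same effect as replacing $h$ by $\one_Bh$. Hence $\Gamma(\one_Bp,q)=\one_B\Gamma(p,q)$, that is,
\begin{equation}\label{eq:Cut}
\dd(\one_Bp)=\one_B\,\dd p,\qquad p\in\cA .
\end{equation}
In particular $(\one_B\cA,\one_B\cT,\dd)$ satisfies Assumption~\ref{ass:Main}. We denote its energy representation, on $\Fock(\one_BH)$, by $U^B$.

An \emph{atom} is an invariant set of positive measure which is not the disjoint union of two such sets. Atoms are the components of positive mass in the ergodic decomposition of $E$. Up to null sets they are disjoint and at most countably many. Let $X_c$ be the complement of their union.

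\begin{theorem}[Irreducibility: diffuse case]\label{t:Diffuse}
The representation $U^{X_c}$ is irreducible. Furthermore, $U$ is irreducible if and only if $U^B$ is irreducible for every atom $B$.
\end{theorem}

\begin{proof}
\emph{1. The diffuse part.}
Fix a probability measure $m'$ equivalent to $m$. Since $X_c$ contains no atom, for each $n$ it has a finite partition $\pi_n$ into invariant sets of $m'$-measure at most $1/n$. For $p,q\in\cA$ set
\[
K_n=\sum_{B\in\pi_n}\big(\one_Bp\otimes\one_Bpq-\one_Bpq\otimes\one_Bp\big).
\]
By~\eqref{eq:Cut} and the Leibniz rule, $\tr K_n=\one_{X_c}\,p^2\dd q$. Again by~\eqref{eq:Cut}, each tensor in~\eqref{eq:Tensors} is the difference of two tensors of the form $\sum_B\one_Bv\otimes\one_Bv'$, with $v,v'\in\cT$ independent of $n$. Since $|v|^2m$ is a finite measure absolutely continuous with respect to $m'$,
\[
\Big\|\sum_{B\in\pi_n}\one_Bv\otimes\one_Bv'\Big\|^2=\sum_{B\in\pi_n}\|\one_Bv\|^2\|\one_Bv'\|^2\leq\|v'\|^2\max_{B\in\pi_n}\|\one_Bv\|^2\longrightarrow0 .
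\]
Thus the vectors $\one_{X_c}\,p^2\dd q$ are attainable. They are total in $\one_{X_c}\cT$, and Theorem~\ref{t:Criterion} applies.

\smallskip\noindent\emph{2. The atoms.}
For invariant $B$, it follows from~\eqref{eq:Cut} and $(\mathrm F3)$ that
\[
U(\exp p\xi)=U^B(\exp\one_Bp\xi)\otimes U^{X\setminus B}(\exp\one_{X\setminus B}\,p\xi).
\]
If $T$ commutes with $U^B$, then $T\otimes1$ commutes with $U$. This proves the `only if' part.

If $U^B$ is irreducible, then the von Neumann algebra $U(\cG)''$ contains $\cB(\Fock(\one_BH))\otimes1$, hence $W(h)$ and $e^{iA(h)}$ for all $h\in\one_BH$. As $B$ ranges over $X_c$ and the atoms, these spaces span a dense subspace of $H$. The `if' part now follows from $(\mathrm F2)$.
\end{proof}

\subsection{Irreducibility: manifold case}\label{ss:Manifold}
We now replace the indicators $\one_B$ by cut-off functions whose squares add up to a given function, as in the IMS localization formula. The error in~\eqref{eq:Cut} is then of order $1/r$. Antisymmetry lets us recover one power of $r$.

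\begin{lemma}[Approximate decompositions]\label{l:Approx}
Let Assumption~\ref{ass:Main} hold, and let $\chi,f\in\cA$ with $|\dd f|\in L^\infty(m)$. Suppose that there is a constant $C$ with the following property. For every sufficiently small $r>0$ there are finitely many functions $\theta_i\in\cA$, measurable sets $B_i$ and numbers $c_i$ such that, $m$-a.e.,
\begin{enumerate}[$(a)$]
\item $\sum_i\theta_i^2=\chi^2$ and $|\theta_i|+r|\dd\theta_i|\leq C\one_{B_i}$;
\item $|f-c_i|\leq Cr$ on $B_i$;
\item $\sum_i\one_{B_i}\leq C$ and $\sum_im(B_i)\leq C$;
\item $m(B_i)\leq Cr^2$.
\end{enumerate}
Then $\chi^2\dd f$ is attainable.
\end{lemma}

\begin{proof}
Set $g_i=\theta_i(f-c_i)\in\cA$ and $K_r=\sum_i(\theta_i\otimes g_i-g_i\otimes\theta_i)$. By the Leibniz rule,
\[
\tr K_r=\sum_i(\theta_i\,\dd g_i-g_i\,\dd\theta_i)=\sum_i\theta_i^2\,\dd f=\chi^2\dd f .
\]
Below, $C'$ denotes constants independent of $r$. By $(a)$ and $(b)$,
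\[
|g_i|\leq C'r\one_{B_i},\qquad |\dd g_i|\leq C'\one_{B_i} .
\]
Let $D_r=\bigcup_iB_i\times B_i$. By $(c)$ and $(d)$,
\[
(m\otimes m)(D_r)\leq C^2r^2,\qquad m\{y:(x,y)\in D_r\}\leq C^2r^2\quad\text{for a.e.\ }x .
\]
Almost every $(x,y)$ lies in at most $C$ of the squares $B_i\times B_i$. Hence the pointwise norms at $(x,y)$ of the three tensors in~\eqref{eq:Tensors} are bounded, respectively, by
\[
C'r^{-1}\one_{D_r}(x,y),\qquad C'|u|(x)\,\one_{D_r}(x,y),\qquad C'r\,|u|(x)\,|u'|(y).
\]
The second and third tensors thus have norm $O(r)$ in $\cT\otimes\cT$. The first, say $S_r$, has norm at most $C'$ and vanishes outside $D_r$. Since $(m\otimes m)(D_r)\to0$, for every $S\in\cT\otimes\cT$ we get
\[
|\la S_r,S\ra|\leq C'\|\one_{D_r}S\|\longrightarrow0\qquad\text{as }r\to0 .
\]
Therefore $(K_{r_n})_n$ is null for any sequence $r_n\to0$.
\end{proof}

\begin{theorem}[Irreducibility: manifold case]\label{t:Manifold}
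Let $(M,m,\gamma)$ be as in Example~\ref{ex:Manifold}, with $d=\dim M\geq2$. Then,
\begin{enumerate}[$(i)$]
\item $U_\gamma$ is irreducible;
\item for every open $O\subset M$, and with respect to $\Fock(H)=\Fock(\one_OH)\otimes\Fock(\one_{M\setminus O}H)$,
\[
U_\gamma\big(C_c^\infty(O,G)\big)''=\cB(\Fock(\one_OH))\otimes1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ Let $\chi,f\in C_c^\infty(M)$, with $\chi$ supported in a chart, which we identify with an open subset of $\R^d$.

\smallskip
\emph{Claim: $\chi^2\dd f$ is attainable.}
Choose $\theta\in C_c^\infty((-1,1)^d)$ with $\sum_{\ell\in\mathbb Z^d}\theta(x-\ell)^2=1$ on $\R^d$. Set
\[
B_\ell=r\ell+(-r,r)^d,\qquad \theta_\ell(x)=\chi(x)\,\theta(x/r-\ell),\qquad c_\ell=f(r\ell),
\]
for those $\ell\in\mathbb Z^d$ such that $B_\ell$ meets $\supp\chi$. For small $r$ these cubes lie in a fixed compact subset of the chart, on which $\gamma$ and the density of $m$ are bounded. Each point lies in at most $2^d$ of them. Conditions $(a)$--$(c)$ of Lemma~\ref{l:Approx} follow. Finally, $m(B_\ell)\leq Cr^d\leq Cr^2$ because $d\geq2$. This is $(d)$, and the claim is proved.

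\smallskip
Every test function $\chi$ in a chart is a difference of squares of test functions. Indeed $4\chi=(\chi+\chi_0)^2-(\chi-\chi_0)^2$ if $\chi_0=1$ on $\supp\chi$. Taking for $f$ cut-off coordinate functions and using a partition of unity, we see that the forms $\chi^2\dd f$ span the space of all smooth compactly supported $1$-forms. By Theorem~\ref{t:Criterion}, already the restriction of $U_\gamma$ to $\cG$ is irreducible.

\smallskip
$(ii)$ If $\psi$ is supported in $O$, then $\beta(\psi)\in\one_OH$, and $\Ad_\psi$ is the identity on $\one_{M\setminus O}H$. So $U_\gamma(\psi)$ acts trivially on the second factor, and acts on the first by the energy representation of the manifold $O$. The latter is irreducible by $(i)$.
\end{proof}

\begin{remark}
The dimension enters only through condition $(d)$. The coupling constant affects only the bound on $\|S_r\|$, which is why no threshold appears. The argument uses two non-commuting directions $\xi$ and $\eta$, and gives nothing after restriction to a torus.
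\end{remark}

\subsection{Some examples}\label{ss:Examples}
Neither theorem requires ellipticity.

\begin{example}[Superposition of lines]
On $\R^2$ consider $E(p)=\int|\partial_1p|^2\,\dd x$. This is the direct integral of the standard forms on the horizontal lines, cf.~\cite{DS23}. Each fibre is one-dimensional, so its energy representation is reducible. Nevertheless the energy representation of $E$ is irreducible, by Theorem~\ref{t:Diffuse}. By Theorem~\ref{t:Manifold}, this remains true if only smooth gauge transformations are allowed.
\end{example}

\begin{example}[Metric measure spaces]
In Example~\ref{ex:Dirichlet}, suppose that the topology of $X$ is induced by a doubling metric $\varrho$, and that
\begin{itemize}
\item the Lipschitz functions with bounded support form a dense subspace of $\dom(E)$, and satisfy $\Gamma(p,p)\leq\mathrm{Lip}(p)^2\,\one_{\{p\neq0\}}$;
\item every ball of radius $r\leq1$ has measure at most $Cr^2$.
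\end{itemize}
Then $U$ is irreducible. Indeed, let $\chi$ and $f$ be Lipschitz with bounded support, and let $(x_i)_i$ be a maximal $r$-separated subset of $\supp\chi$. Set
\[
b_i=\big(2-\varrho(\,\cdot\,,x_i)/r\big)^+,\qquad \theta_i=\chi\,b_i\Big(1\vee\sum_jb_j^2\Big)^{-1/2},\qquad B_i=\{b_i>0\},\qquad c_i=f(x_i).
\]
On $\supp\chi$ we have $\sum_jb_j^2\geq1$. By the doubling property the balls $B_i$ have bounded overlap, so $\mathrm{Lip}(\theta_i)=O(1/r)$. Lemma~\ref{l:Approx} thus shows that $\chi^2\dd f$ is attainable. These vectors are total by the argument in Example~\ref{ex:Dirichlet}.
\end{example}

\subsection{Some applications}\label{ss:Appl}
Throughout, $(M,m,\gamma)$ is as in Theorem~\ref{t:Manifold}.

\subsubsection*{Inequivalence}
The kernels in the proof of Theorem~\ref{t:Manifold} do not depend on $\gamma$. This allows us to read off $\gamma$ from the representation.

\begin{corollary}
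If a non-zero bounded operator $T$ satisfies $U_\gamma(\psi)T=TU_{\gamma'}(\psi)$ for all $\psi$, then $\gamma=\gamma'$ $m$-a.e.
\end{corollary}

\begin{proof}
We mark with a prime the objects belonging to $\gamma'$. Let $\phi=p\xi$, and let $w$ be a smooth compactly supported $\fg$-valued $1$-form. Since the same kernels are null for both $\gamma$ and $\gamma'$, Step~1 in the proof of Theorem~\ref{t:Criterion} gives
\[
\la J(\phi)F,TF'\ra=-\la F,TJ'(\phi)F'\ra,\qquad \la A(w)F,TF'\ra=\la F,TA'(w)F'\ra
\]
for all $F\in\cP$ and $F'\in\cP'$. It follows that $\la RF,TF'\ra=\la F,TR'F'\ra$, where
\[
R=A(\ad_\phi w)-[J(\phi),A(w)]
\]
and $R'$ is defined likewise. By~\eqref{eq:Lambda} and the canonical commutation relations, $R$ is the scalar $2\la\dd\phi,w\ra_H$. As $T\neq0$, we conclude that $\la\dd\phi,w\ra_H=\la\dd\phi,w\ra_{H'}$.

In a chart, choose $w=\chi\,\dd x_l\otimes\xi$ with $\xi\neq0$, and $p=x_j$ near $\supp\chi$. Then $\int\chi\,(\gamma-\gamma')(\dd x_j,\dd x_l)\,\dd m=0$ for every test function $\chi$, which proves the assertion.
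\end{proof}

\subsubsection*{Principal bundles}
Let $P\to M$ be a principal $G$-bundle with a smooth connection $\nabla$. Let $H$ be the space of square-integrable $1$-forms with values in the adjoint bundle. Formula~\eqref{eq:U}, with $\beta(\psi)=\nabla-\psi\nabla\psi^{-1}$, defines a representation $U_\nabla$ of the group of compactly supported gauge transformations of $P$.

\begin{corollary}
The representation $U_\nabla$ is irreducible.
\end{corollary}

\begin{proof}
Let $O$ be open and relatively compact in the domain of a trivialization, in which $\nabla=\dd+\alpha$. Then $\alpha_O=\one_O\alpha$ belongs to $H$. For $\psi$ supported in $O$ we have $\beta(\psi)=\dd\psi\,\psi^{-1}+\alpha_O-\Ad_\psi\alpha_O$, and so
\[
U_\nabla(\psi)=W(\alpha_O)\,W(\dd\psi\,\psi^{-1})\,\Fock(\Ad_\psi)\,W(\alpha_O)^{-1}.
\]
By Theorem~\ref{t:Manifold}$(ii)$, these operators generate $\cB(\Fock(\one_OH))\otimes1$. The spaces $\one_OH$ span a dense subspace of $H$, and we conclude by $(\mathrm F2)$.
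\end{proof}

\subsubsection*{Compact groups}
Finally, let $G$ be compact and connected but not necessarily semisimple, for instance $G=\mathrm U(N)$. Then $\fg$ is the orthogonal sum of its centre $\mathfrak z$ and of $\mathfrak s=[\fg,\fg]$, and accordingly $\beta=\beta_{\mathfrak z}+\beta_{\mathfrak s}$. Set $U_{\mathfrak s}(\psi)=W(\beta_{\mathfrak s}(\psi))\Fock(\Ad_\psi)$ on $\Fock(\cT\otimes\mathfrak s)$. Let $Z$ be the dual of the space of smooth compactly supported $\mathfrak z$-valued $1$-forms, and let $\nu$ be the Gaussian measure on $Z$ with characteristic functional $e^{-\|h\|^2/2}$.

\begin{corollary}
The representation $U_\gamma$ is equivalent to the direct integral
\[
\int_Z^\oplus U_\zeta\,\dd\nu(\zeta),\qquad U_\zeta(\psi)=e^{i\la\zeta,\beta_{\mathfrak z}(\psi)\ra}\,U_{\mathfrak s}(\psi),
\]
and every $U_\zeta$ is an irreducible representation.
\end{corollary}

\begin{proof}
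The adjoint action is trivial on $\mathfrak z$. Hence $\beta_{\mathfrak z}$ is additive, and $U_\gamma(\psi)=W(\beta_{\mathfrak z}(\psi))\otimes U_{\mathfrak s}(\psi)$ by $(\mathrm F3)$. As noted after~\eqref{eq:U}, the first factor is equivalent to the multiplication by $e^{i\la\zeta,\beta_{\mathfrak z}(\psi)\ra}$ on $L^2(\nu)$. This gives the direct integral. On maps with values in the semisimple group $[G,G]$, each $U_\zeta$ coincides with the energy representation for that group, which is irreducible by Theorem~\ref{t:Manifold}.
\end{proof}

\section{Appendix}

The following bound was used in Proposition~\ref{p:Key}. It fails for the product $a(h)a^*(k)$, since the scalar product is not a bounded functional on $H\otimes H$ when $H$ is infinite-dimensional. This is the reason for normal ordering.

\begin{lemma}\label{l:Wick}
For every $F\in\cP$, each of the assignments
\[
h\otimes k\mapsto a^*(h)a^*(k)F,\qquad h\otimes k\mapsto a^*(h)a(k)F,\qquad h\otimes k\mapsto a(h)a(k)F
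\]
extends to a bounded real-linear map $H\otimes H\to\Fock(H)$. In particular, each maps weakly null sequences to weakly null sequences.
\end{lemma}

\begin{proof}
We may take $F$ as in~\eqref{eq:Monomial}. The first map sends $S\in H\otimes H$ to $\sqrt{(N+1)(N+2)}$ times the symmetrization of $S\otimes F$, and is therefore bounded.

Let $C_l\colon H\otimes H\to H$ be the contraction $h\otimes k\mapsto\la k,h_l\ra h$, which has norm at most $\|h_l\|$. The second map is $S\mapsto\sum_la^*(C_lS)F_l$. It is bounded because $\|a^*(h)F_l\|\leq\sqrt N\,\|h\|\,\|F_l\|$.

The third map is $S\mapsto\sum_{j\neq l}\la S,h_j\otimes h_l\ra F_{jl}$, which is bounded by the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
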